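\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\DD}{\mathbb D}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bB}{\mathbf B}
\newcommand{\bW}{\mathbf W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{Analytic and Gevrey regularity for the law of a stochastic differential equation driven by fractional Brownian motions}
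\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider a differential equation with analytic vector fields, driven by a fractional Brownian motion with Hurst parameter $H>1/4$. We prove that the density of the solution is real analytic wherever the equation is elliptic, and that it belongs to the Gevrey class of order $r(H+\frac12)$ wherever the brackets of length at most $r$ of the noise vector fields span the space, $r\ge2$. We show that this order is optimal for every $r\geq 2$ and every $H>1/4$. The assumptions are local, brackets with the drift are also treated, and the same bounds hold for expectations of bounded Borel functions of the solution as functions of the starting point. The proof rests on the Taylor expansion of the flow in the complex domain and uses no Malliavin calculus.
\end{abstract}

\tableofcontents

\newpage

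\section{Introduction}

The present work has a deterministic part and a probabilistic part. The deterministic part deals with the equation
\begin{equation}\label{rde}
dX_t=\sum_{i=0}^d V_i(X_t)\,d\by^i_t,\qquad X_0=x,
\end{equation}
where $\by$ is a geometric rough path and the $V_i$ are smooth vector fields on $\R^n$, analytic near some point. Following Ben Arous \cite{BA}, Baudoin and Zhang \cite{BZ} proved that the expansion of $X_t$ in iterated integrals converges for a short time when the driving path is H\"older with exponent greater than $1/2$. Feng and Zhang \cite{FZ} extended this to rough paths. The argument of \cite{BZ} is to let the equation run in the complex domain. We put the same complex flow to a different use. We show that a short piece of the driving path can be replaced by another piece so as to move the solution along one prescribed Lie bracket. We then show that $M$ independent replacements of this kind reduce an oscillating average by a factor $2^{-M}$.

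The probabilistic part deals with the equation
\begin{equation}\label{sde}
dX_t^x=V_0(X_t^x)\,dt+\sum_{i=1}^d V_i(X_t^x)\,dB^i_t,\qquad X^x_0=x,
\end{equation}
where $B$ is a $d$-dimensional fractional Brownian motion with Hurst parameter $H>1/4$. A principal purpose of stochastic Taylor expansions is to understand the law of $X^x_t$. The expansion converges in general only up to a random time, so it does not tell how much of the analyticity of the vector fields passes to the law at a fixed time. Does the Taylor series of the density $p_t(x,\cdot)$ converge? If it does not, how fast can its coefficients grow? Recall that a smooth function $u$ is in the Gevrey class $G^s$ if locally $|\partial^\alpha u|\le C^{|\alpha|+1}(|\alpha|!)^s$, and that $G^1$ is the class of analytic functions. Suppose that the $V_i$ are analytic near a point $x_*$. Theorems \ref{main} and \ref{sharp} give the following answers.
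\begin{enumerate}
\item If $V_1(x_*),\dots,V_d(x_*)$ span $\R^n$, then $p_t(x,\cdot)$ is analytic near $x_*$.
\item If the brackets of $V_1,\dots,V_d$ of length at most $r$ span $\R^n$ at $x_*$, with $r\ge2$, then near $x_*$
\[
p_t(x,\cdot)\in G^{s},\qquad s=r\Big(H+\frac12\Big).
\]
\item For every $r\ge 2$ and every $H>1/4$, this value of $s$ cannot be lowered.
\end{enumerate}
Theorem \ref{main} also covers the full parabolic H\"ormander condition and the function $x\mapsto\E f(X^x_t)$ for bounded Borel $f$. Its bounds are uniform as $t\to\infty$.

Earlier work on \eqref{sde} gives $C^\infty$ regularity. For $H>1/2$ this is due to Hu and Nualart \cite{HN} in the elliptic case, and to Baudoin and Hairer \cite{BH} under H\"ormander's condition at the starting point. For $H<1/2$, existence of the density is due to Cass and Friz \cite{CF}, and smoothness to Hairer and Pillai \cite{HP} and to Cass, Hairer, Litterer and Tindel \cite{CHLT}. Estimates of the density, and of derivatives of a fixed order, are in \cite{BNOT,BOZ,GOT}. These works use Malliavin calculus and do not control the growth of the derivatives with their order. To our knowledge, no general analyticity or Gevrey theorem was available for $H\neq1/2$, even in the elliptic case. For $H=1/2$ our exponent equals $r$. This is the exponent in the theorem of Derridj and Zuily \cite{DZ} on sums of squares of analytic vector fields (see also \cite{ABC}), and our example is modelled on an operator of M\'etivier \cite{Me}. The proofs of those results use a partial differential equation, which is not available when $H\ne1/2$.

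The exponent arises as follows. To test the law at a frequency $\xi$, we use only the noise on $[t-\delta,t]$. Outside an event of probability $\exp(-c\delta^{-2H})$, the flow over this interval is holomorphic and close to the identity. We cut the interval into $K=\delta^{-2H}$ blocks. On each block, a bracket of length $r$ can move the solution by $(\delta/K)^{rH}=K^{-r(H+1/2)}$. This is enough to reverse the sign of $e^{i\xi\cdot X_t}$ when $|\xi|$ is of order $K^{r(H+1/2)}$, and the blocks together produce a factor $e^{-cK}$.

Several ingredients have precedents. The description of analytic and Gevrey functions by the Fourier--Bros--Iagolnitzer transform is classical \cite{Sj,Ch}. Working on a short final interval is an idea of Fournier and Printems \cite{FP}. Passing through the law of the truncated signature goes back to Kusuoka and Stroock \cite{KS}; see also \cite{GOT}. We extract coin tosses from the noise by Nummelin's splitting \cite{Nu}, which Bally and Rey \cite{BR} used for regularity questions. The pairing of terms with opposite phases is in the spirit of Dolgopyat \cite{Do}. Complex shifts of Gaussian integrals appear in Malliavin and Taniguchi \cite{MT}, and we use Borell's inequality as in Cass, Litterer and Lyons \cite{CLL}.

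\section{Taylor expansion and cancellations for differential equations driven by rough paths}

This section contains the deterministic estimates. It is arranged as follows.
\begin{enumerate}
\item Section 2.1 collects the facts on rough paths that we use.
\item Section 2.2 gives the criterion by which we shall recognize Gevrey functions.
\item Section 2.3 recalls the Taylor expansion of the complex flow.
\item Section 2.4 explains how to change a signature by a prescribed bracket.
\item Section 2.5 contains the cancellation theorem.
\end{enumerate}
Throughout, $V_0,\dots,V_d$ are smooth on $\R^n$ and analytic near the origin. We write $\BB_r\subset\R^n$ and $\DD_r\subset\C^n$ for the closed Euclidean balls of radius $r$ centred at $0$, and $z\cdot w=\sum_j z_jw_j$. For a word $I=(i_1,\dots,i_k)\in\{0,\dots,d\}^k$ we put $|I|=k$ and
\[
V_I=[V_{i_1},[V_{i_2},\dots,[V_{i_{k-1}},V_{i_k}]\dots]].
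\]
The positive constants $C$ and $c$ may change from line to line.

\subsection{Preliminaries: Rough paths}

Fix $1\le q<p$ with $1/p+1/q>1$. By a rough path we mean a geometric $p$-rough path. We write $\|\bx\|_J$ for its homogeneous $p$-variation norm on an interval $J$, and omit $J$ when it is the whole interval of definition. The $q$-variation norm of an ordinary path $h$ is $\|h\|_{q,J}$. The dilation of $\bx$ by a scalar $\lambda$ is written $\lambda\bx$. The following facts are in \cite[Chapters 9--11]{FV}.
\begin{enumerate}
\item[(R1)] For continuous $h$ of finite $q$-variation, the translation $T_h\bx$, which extends $x\mapsto x+h$, is continuous in $(h,\bx)$, and
\[
\|T_h\bx\|_J\le C(\|\bx\|_J+\|h\|_{q,J}).
\]
In particular, time can be added to a rough path $\bx$ in $\R^d$ as a coordinate of index $0$. The resulting path $\bar\bx$ satisfies $\|\bar\bx\|_J\le C(\|\bx\|_J+|J|)$.
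\item[(R2)] The iterated integrals $\by^{i_1\dots i_k}$ are continuous functions of $\by$. The signature truncated at level $N$,
\[
S_N(\by)=1+\sum_{k=1}^N\sum_{i_1,\dots,i_k}\by^{i_1\dots i_k}e_{i_1}\cdots e_{i_k},
\]
belongs to $\exp\fg$, where $\fg$ is the free nilpotent Lie algebra of step $N$ on $e_0,\dots,e_d$. Concatenation of paths multiplies signatures, and time reversal inverts them.
\item[(R3)] For smooth compactly supported vector fields, \eqref{rde} defines a flow of diffeomorphisms. The solution is continuous in $\by$, uniformly in the starting point. It stays within distance $C\|\by\|$ of its starting point if $\|\by\|\le1$. Time reversal inverts the flow.
\end{enumerate}
We write $e_I\in\fg$ for the bracket of the $e_i$ corresponding to $V_I$, and $\fg'=[\fg,\fg]$. The norm on $\fg$ is the one for which the words $e_{i_1}\cdots e_{i_k}$ are orthonormal.

\subsection{A criterion for Gevrey regularity}

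For $\xi\in\R^n$, $y\in\DD_1$ and a finite signed measure $\mu$ on $\R^n$, let
\[
\varphi(z)=\varphi_{y,\xi}(z)=\xi\cdot(z-y)+i|\xi|\,(z-y)\cdot(z-y),\qquad
\cF\mu(y,\xi)=\int e^{i\varphi_{y,\xi}(x)}\mu(dx).
\]
For real $x$ we have
\begin{equation}\label{modulus}
|e^{i\varphi(x)}|\le\exp\big(2|\xi||\im y|-|\xi||x-\re y|^2\big).
\end{equation}
The next lemma is classical \cite{Sj,Ch}. We include the proof because we need uniform constants.

\begin{lemma}\label{fbi}
Let $s\ge1$, $0<\rho\le1/8$ and $c>0$. Suppose that $\mu$ has total variation at most $A$ and that
\[
|\cF\mu(y,\xi)|\le A\exp\big(2|\xi||\im y|-c|\xi|^{1/s}\big),\qquad y\in\DD_\rho,\ \xi\in\R^n.
\]
Then $\mu$ has a smooth density $u$ in the interior of $\BB_{\rho/2}$, and $|\partial^\alpha u|\le AC^{|\alpha|+1}(|\alpha|!)^s$ there. The constant $C$ depends only on $n,s,\rho,c$.
\end{lemma}

\begin{proof}
By \eqref{modulus}, restricting $\mu$ to $\BB_{1/4}$ preserves the hypothesis, up to a change of $c$ and a constant factor in $A$. So we assume that $\mu$ is carried by $\BB_{1/4}$.

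Let $g$ be smooth with support in $\BB_{\rho/2}$, and let $x\in\BB_{1/4}$. In the formula
\[
g(x)=\lim_{\eta\downarrow0}(2\pi)^{-n}\iint e^{i\zeta\cdot(x-y)-\eta\zeta\cdot\zeta}g(y)\,d\zeta\,dy
\]
we move the contour to $\zeta=\xi+i|\xi|(x-y)$, $\xi\in\R^n$. This is allowed because $\re(\zeta\cdot\zeta)\ge\frac34|\xi|^2$ during the deformation. The exponent $i\zeta\cdot(x-y)$ becomes $i\varphi_{y,\xi}(x)$, and the Jacobian is $1+i\xi\cdot(x-y)/|\xi|$. Since $|\nabla_y\varphi|\ge|\xi|$ and $\im\varphi\ge0$, integrations by parts show that the integral in $y$ decays faster than any power of $|\xi|$, uniformly in $x$ and $\eta$. Letting $\eta\to0$ and integrating against $\mu$, we obtain
\[
\int g\,d\mu=(2\pi)^{-n}\int\Big(\int G(y,\xi)g(y)\,dy\Big)d\xi,\qquad
G(y,\xi)=\int e^{i\varphi_{y,\xi}(x)}\Big(1+\frac{i\xi\cdot(x-y)}{|\xi|}\Big)\mu(dx).
\]
For $|\xi|\le1$, the function $G(\cdot,\xi)$ is holomorphic and bounded by $CA$ on $\DD_1$. For $|\xi|\ge1$ we use the identity $G=\frac12(1+i|\xi|^{-2}\xi\cdot\nabla_y)\cF\mu$ and Cauchy's inequalities on polydiscs of radius $c'|\xi|^{1/s-1}$, with $c'$ small. For $y\in\BB_{\rho/2}$ and $|\alpha|=k$ they give
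\[
|\partial_y^\alpha G(y,\xi)|\le AC^{k+1}k!\,|\xi|^{(1-1/s)k}\exp\big(-\tfrac c2|\xi|^{1/s}\big).
\]
The integral of the right side in $\xi$ is at most $AC^{k+1}(k!)^s$. Hence $u=(2\pi)^{-n}\int G(\cdot,\xi)\,d\xi$ has the required properties.
\end{proof}

\subsection{Taylor expansion of the flow}

Choose $r_0\in(0,1]$ such that the $V_i$ extend holomorphically to a neighbourhood of $\DD_{3r_0}$. Multiply the extensions by a real smooth cutoff function equal to $1$ on $\DD_{3r_0}$. For a rough path $\by$ in $\C^{d+1}\simeq\R^{2d+2}$, let $\Phi_\by:\C^n\to\C^n$ be the flow of \eqref{rde}, for these modified fields, from the initial time to the terminal time. Part 2 of the next proposition is the expansion of \cite{BZ,FZ}, and the proof is theirs.

\begin{proposition}\label{taylor}
There is $C_0\ge1$ such that the following holds whenever $C_0\|\by\|\le r_0$.
\begin{enumerate}
\item Every solution stays within distance $C_0\|\by\|$ of its starting point, and $\Phi_\by$ is holomorphic near $\DD_{r_0}$.
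\item For $N\ge1$ and $z\in\DD_{r_0}$,
\[
\Big|\Phi_\by(z)-z-\sum_{k=1}^N\sum_{i_1,\dots,i_k}(V_{i_1}\cdots V_{i_k}\mathrm{id})(z)\,\by^{i_1\dots i_k}\Big|\le(N+1)r_0\Big(\frac{C_0\|\by\|}{r_0}\Big)^{N+1}.
\]
\item If $h$ is smooth, $\Phi_{T_{\lambda h}\by}(z)$ is holomorphic in $(\lambda,z)$, for $z\in\DD_{r_0}$ and for $\lambda$ in any disc on which $C_0\|T_{\lambda h}\by\|\le r_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The bound on the displacement is (R3). It shows that solutions starting near $\DD_{r_0}$ remain inside $\DD_{3r_0}$, and the same is then true along smooth approximations of $\by$. Along a smooth path, such solutions are holomorphic in the starting point and in any complex parameter on which the path depends affinely. Passing to the locally uniform limit proves 1 and 3.

The same argument shows that $\lambda\mapsto\Phi_{\lambda\by}(z)-z$ is holomorphic and bounded by $r_0$ on the disc of radius $r_0/(C_0\|\by\|)$. By the change of variable formula, its coefficient of order $k$ is the inner sum in 2. By Cauchy's inequalities, the remainder after order $N$ is bounded by $(N+1)r_0$ on the disc. It vanishes to order $N+1$ at $0$, so the Schwarz lemma gives 2.
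\end{proof}

If $\by$ is real, $\Phi_\by$ preserves $\R^n$. If also $C_0\|\by\|\le r_0$, it agrees on $\BB_{r_0}$ with the flow of the original vector fields.

\subsection{Changing a signature by a bracket}

Fix $N\ge2$. For a rough path $\bx$ in $\R^d$ indexed by $[0,1]$, write $S(\bx)=S_N(\bar\bx)$. We pair perturbations of $\bx$ in such a way that the signatures in each pair differ exactly by a prescribed factor.

\begin{proposition}\label{switch}
There is a finite-dimensional space $E\subset C_c^\infty((0,1);\R^d)$ with the following property. Let $\gamma$ be a nondegenerate Gaussian measure on $E$ and let $A>0$. Then there exist $\pi_0\in(0,1)$, a compactly supported probability measure $\nu$ on $E$, and a bounded continuous map $\tau(h,\bx,Z)\in E$, defined for $h\in\operatorname{supp}\nu$, $\|\bx\|\le A$ and $Z\in\fg'$ with $|Z|\le A$, such that
\begin{equation}\label{pair}
S(T_{\tau(h,\bx,Z)}\bx)=S(T_h\bx)\exp Z
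\end{equation}
and, for all such $\bx$ and $Z$,
\begin{equation}\label{minor}
\gamma\ge\pi_0\,\frac{\nu+\tau(\cdot,\bx,Z)_*\nu}{2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Pi:\fg\to\fg'$ be the projection which removes the part of degree one. For $h\in W_0^{1,1}([0,1];\R^d)$ put $F_\bx(h)=\Pi\log S(T_h\bx)$. Since $h(0)=h(1)=0$, the part of degree one of $\log S(T_h\bx)$ does not depend on $h$.

\emph{Step 1: a regular point when $\bx=0$.} Partition $[0,1]$ into $d+1$ Borel sets, each of which has positive measure in every interval. Let $\dot h$ be constant on each set, with $d+1$ affinely independent values. After subtracting the mean of $\dot h$, we have $h\in W^{1,1}_0$. Let $S_u$ be the signature of $\bar h$ on $[0,u]$. For $k\in W_0^{1,1}$,
\begin{equation}\label{diffS}
\frac{d}{d\eta}\Big|_{\eta=0}S(h+\eta k)\,S(h)^{-1}=\sum_{i=1}^d\int_0^1S_ue_iS_u^{-1}\,\dot k^i_u\,du\ \in\fg'.
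\end{equation}
Let $\lambda\in\fg^*$ vanish on all these elements, and put $f_w(u)=\lambda(S_uwS_u^{-1})$ for $w\in\fg$. Then $f_{e_i}$ is constant for $1\le i\le d$. Whenever $f_w$ is constant,
\[
0=\dot f_w=f_{[e_0,w]}+\sum_{j=1}^d\dot h^jf_{[e_j,w]}\qquad\text{almost everywhere}.
\]
The functions $f_{[e_j,w]}$ are continuous, so the choice of $\dot h$ forces $f_{[e_j,w]}=0$ for all $0\le j\le d$. By induction and evaluation at $u=0$, the form $\lambda$ vanishes on every $e_I$ with $|I|\ge2$ whose last letter is not $0$. These brackets span $\fg'$. Thus the elements \eqref{diffS} fill $\fg'$, which means that $dF_0(h)$ is onto.

The map $F_0$ is a continuous polynomial on $W_0^{1,1}$, and $C_c^\infty$ is dense in this space. So there are a finite-dimensional $E\subset C_c^\infty$ and $h_0\in E$ such that $dF_0(h_0)$ maps $E$ onto $\fg'$. Choose a linear map $\Lambda$ from $E$ to a Euclidean space such that $(F_0|_E,\Lambda)$ has an invertible differential at $h_0$.

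\emph{Step 2: small $\bx$ and $Z$.} Consider the following equation for $h'\in E$:
\[
\big(F_\bx(h'),\Lambda h'\big)=\big(\Pi\log(S(T_h\bx)\exp Z),\Lambda h\big).
\]
Both sides are polynomials in $(h',h,Z)$ of bounded degree, with coefficients continuous in $\bx$. Indeed, they are such polynomials for smooth $\bx$, and their values are continuous in $\bx$ by (R1) and (R2). We apply the implicit function theorem at $h'=h=h_0$, $Z=0$, $\bx=0$, with the coefficients as parameters. It gives $a_1>0$, a closed ball $D$ centred at $h_0$, and a bounded continuous solution $h'=\tau_1(h,\bx,Z)$ for $h\in D$, $\|\bx\|\le a_1$, $|Z|\le a_1$. At the base point $\partial_h\tau_1=\mathrm{Id}$, so we may assume $|\partial_h\tau_1-\mathrm{Id}|\le1/2$ throughout. The map $\tau_1$ satisfies \eqref{pair}, because the logarithms of the two sides also have the same part of degree one.

\emph{Step 3: dilation.} Let $R=\max(1,A/a_1)$. Let $\Delta_R$ be the automorphism with $\Delta_Re_0=e_0$ and $\Delta_Re_i=Re_i$ for $i\ge1$, so that $S(R\bx)=\Delta_RS(\bx)$. Every word occurring in an element $Z\in\fg'$ has a nonzero letter, so $|\Delta_R^{-1}Z|\le|Z|/R$. Hence
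\[
\tau(h,\bx,Z)=R\,\tau_1(R^{-1}h,R^{-1}\bx,\Delta_R^{-1}Z),\qquad h\in RD,
\]
is well defined and satisfies \eqref{pair}. Let $\nu$ be the uniform law on $RD$. The map $\tau(\cdot,\bx,Z)$ is injective, with Jacobian at least $2^{-\dim E}$. So $\nu$ and its image have uniformly bounded densities and supports, which gives \eqref{minor}.
\end{proof}

\subsection{The cancellation theorem}

The following lemma says that approximate changes of sign multiply, provided that they hold in a complex neighbourhood.

\begin{lemma}\label{schwarz}
Let $\psi_1,\dots,\psi_M$, with values in $\C^n$, and $m_1,\dots,m_M$, with values in $\C$, be holomorphic near the closed ball of centre $z_0\in\C^n$ and radius $4M\eta$. Suppose that on this ball
\[
|\psi_k(z)-z|\le\eta,\qquad|1+m_k(z)|\le\tfrac12.
\]
Put $Q_ka=\frac12(a+m_k\,a\circ\psi_k)$. Then $|(Q_1\cdots Q_M1)(z_0)|\le2^{-M}$.
\end{lemma}

\begin{proof}
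Suppose that $a$ is holomorphic, with $|a|\le1$, on the ball of radius $4k\eta$, and let $z$ belong to the ball of radius $4(k-1)\eta$. The function $\lambda\mapsto a(z+\lambda(\psi_k(z)-z))-a(z)$ vanishes at $0$ and is bounded by $2$ for $|\lambda|\le4$. By the Schwarz lemma, $|a(\psi_k(z))-a(z)|\le1/2$. Therefore
\[
|Q_ka(z)|\le\tfrac12|a(z)-a(\psi_k(z))|+\tfrac12|1+m_k(z)|\,|a(\psi_k(z))|\le\tfrac12.
\]
We apply this for $k=M,M-1,\dots,1$.
\end{proof}

\begin{theorem}\label{cancel}
Let $2\le|I|\le N$ and $\kappa>0$. For every sufficiently small $\rho>0$ there is $C>0$ with the following property. Let $\xi\in\R^n$ satisfy $|\xi|\ge C$ and $|\xi\cdot V_I(0)|\ge\kappa|\xi|$, and put
\[
\theta=\frac{\pi}{\xi\cdot V_I(0)}.
\]
Let $\by$ be a rough path in $\R^{d+1}$ with $C_0\|\by\|\le\rho$. Let $J_1,\dots,J_M$ be nonoverlapping subintervals of its domain, listed from left to right, with $M\le|\xi|/C$. For each $k$ let $\by_k$ be a real rough path on $J_k$ such that
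\[
S_N(\by_k)=S_N(\by|_{J_k})\exp(\theta e_I),\qquad(\|\by\|_{J_k}+\|\by_k\|)^{N+1}\le\theta^2.
\]
For $\sigma\in\{0,1\}^M$, let $\Phi_\sigma$ be the flow of the path obtained from $\by$ by substituting $\by_k$ for $\by|_{J_k}$ whenever $\sigma_k=1$. Then for $z\in\BB_{3\rho}$, $y\in\DD_\rho$ and $j\in\{0,1\}$,
\[
\Big|2^{-M}\sum_\sigma e^{i\varphi_{y,\xi}(\Phi_\sigma(z))}\big(\det\Phi_\sigma'(z)\big)^j\Big|\le C\,2^{-M}e^{2|\xi||\im y|}.
\]
\end{theorem}

\begin{proof}
We take $\rho\le r_0/20$ small, and then $|\xi|$ large, so that in particular $|\theta|\le\rho^2$. The constants in the symbols $O(\cdot)$ depend only on $p$, $I$, $N$ and the vector fields.

Let $\phi_k^0$ and $\phi_k^1$ be the flows of $\by|_{J_k}$ and $\by_k$. Let $\Psi_k$ be the flow of $\by$ from the right end of $J_k$ to the terminal time, and put
\[
\psi_k=\Psi_k\circ\phi_k^1\circ(\phi_k^0)^{-1}\circ\Psi_k^{-1}.
\]
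If the substitutions are made from left to right, the one on $J_k$ composes the total flow with $\psi_k$ on the left. Thus, with $\psi_k^0=\mathrm{id}$ and $\psi_k^1=\psi_k$,
\begin{equation}\label{factor}
\Phi_\sigma=\psi_M^{\sigma_M}\circ\dots\circ\psi_1^{\sigma_1}\circ\Phi_\by.
\end{equation}

The map $\phi_k^1\circ(\phi_k^0)^{-1}$ is the flow of the reversal of $\by|_{J_k}$ followed by $\by_k$. This path has truncated signature $\exp(\theta e_I)=1+\theta e_I+O(\theta^2)$. Proposition \ref{taylor} gives
\[
\phi_k^1\circ(\phi_k^0)^{-1}(w)=w+\theta V_I(w)+O(\theta^2),\qquad w\in\DD_{r_0}.
\]
The maps $\Psi_k^{\pm1}$ are holomorphic on $\DD_{r_0}$ and move points by at most $\rho$. Hence $\Psi_k'=\mathrm{Id}+O(\rho)$ on $\DD_{r_0/2}$. It follows that $\psi_k$ is holomorphic on $\DD_{6\rho}$ and that
\[
\psi_k(w)=w+\theta V_I(0)+O(\rho|\theta|),\qquad w\in\DD_{6\rho}.
\]
On $\DD_{6\rho}$ we also have $\nabla\varphi=\xi+O(\rho|\xi|)$. Since $|\theta||\xi|\le\pi/\kappa$, we find on $\DD_{5\rho}$
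\[
\varphi\circ\psi_k-\varphi=\pi+O(\rho/\kappa),\qquad\det\psi_k'=1+O(|\theta|).
\]
So if $\rho$ is small enough, the function $m_k=e^{i(\varphi\circ\psi_k-\varphi)}(\det\psi_k')^j$ satisfies $|1+m_k|\le1/2$ on $\DD_{5\rho}$.

Put $z_0=\Phi_\by(z)\in\BB_{4\rho}$. By \eqref{factor} and the chain rule, the average in the statement equals
\[
e^{i\varphi(z_0)}\big(\det\Phi_\by'(z)\big)^j\,(Q_1\cdots Q_M1)(z_0).
\]
Lemma \ref{schwarz} applies with $\eta=O(|\theta|)$, because $4M\eta\le\rho$ when $M\le|\xi|/C$ and $C$ is large. The determinant is bounded by Cauchy's inequalities, and $e^{i\varphi(z_0)}$ is bounded by \eqref{modulus}.
\end{proof}

\section{Regularity of the law for stochastic differential equations driven by fractional Brownian motions}

We come to the probabilistic part. Let $H\in(1/4,1)$, and let $B^1,\dots,B^d$ be independent centred Gaussian processes, indexed by $\R$, with covariance
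\[
\E B^i_tB^i_u=\tfrac12\big(|t|^{2H}+|u|^{2H}-|t-u|^{2H}\big).
\]
Since $H>1/4$, we can choose the exponents of Section 2.1 so that
\[
1\le q<p,\qquad\frac1p<H,\qquad\frac1q<H+\frac12,\qquad\frac1p+\frac1q>1.
\]
The process $B$ has a canonical lift $\bB$ to a rough path \cite{CQ}, and \eqref{sde} is the equation driven by $\bar\bB$. It is a Young equation for $H>1/2$ and a Stratonovich equation for $H=1/2$. We make no growth assumption on the smooth fields $V_i$. If the solution can explode, the law of $X_t^x$ means its law on the event that explosion has not occurred by time $t$.

\begin{definition}
Let $I\ne(0)$ be a word with $n_0$ letters equal to $0$ and $n_1$ other letters. Its index is $s(I)=1$ if $|I|=1$, and
\[
s(I)=n_1\Big(H+\frac12\Big)+n_0\Big(1+\frac1{2H}+a_H\Big)\quad\text{if }|I|\ge2,\qquad\text{where }a_H=\max\Big(0,H-\frac12\Big).
\]
\end{definition}

For $|I|\ge2$ we have $s(I)\ge|I|(H+\frac12)>1$. Here is the main result.

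\begin{theorem}\label{main}
Let $s\ge1$. Suppose that $V_0,\dots,V_d$ are smooth on $\R^n$ and analytic near $x_*$, and that
\[
\operatorname{span}\{V_I(x_*):\ I\ne(0),\ s(I)\le s\}=\R^n.
\]
Then there are a neighbourhood $U$ of $x_*$ and a constant $C$ such that the following holds for all $t>0$ and all multi-indices $\alpha$.
\begin{enumerate}
\item For every $x\in\R^n$, the law of $X_t^x$ has a smooth density $p_t(x,\cdot)$ on $U$, and
\[
\sup_{y\in U}|\partial_y^\alpha p_t(x,y)|\le e^{Ct^{-2H}}C^{|\alpha|+1}(|\alpha|!)^s.
\]
\item Suppose that for each $x$ the solution almost surely does not explode. Then for every Borel function $f$ with $|f|\le1$, the function $x\mapsto\E f(X_t^x)$ is smooth on $U$, and
\[
\sup_{x\in U}|\partial_x^\alpha\E f(X_t^x)|\le e^{Ct^{-2H}}C^{|\alpha|+1}(|\alpha|!)^s.
\]
\end{enumerate}
In particular, one can take $s=1$ if $V_1,\dots,V_d$ span $\R^n$ at $x_*$, and $s=r(H+\frac12)$ if their brackets of length at most $r$ do, $r\ge2$.
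\end{theorem}

The proof occupies Sections 3.1 and 3.2, where we take $x_*=0$. The optimality of the exponent is proved in Section 3.3.

\subsection{Gaussian estimates}

The Cameron--Martin space $\cH$ of $B$ is the completion of $\{h-h(0):h\in C_c^\infty(\R;\R^d)\}$ for the norm
\begin{equation}\label{cm}
\|h\|_\cH^2=c_H\int_\R|\lambda|^{2H+1}|\hat h(\lambda)|^2d\lambda.
\end{equation}
We recall that for $0<a<1$,
\begin{equation}\label{gagliardo}
\int_\R|\lambda|^{2a}|\hat h(\lambda)|^2d\lambda=c_a\iint_{\R^2}\frac{|h(u)-h(v)|^2}{|u-v|^{1+2a}}\,du\,dv.
\end{equation}
We use the following results. The first three are in \cite[Chapter 15 and Appendix A]{FV}, and the last is Borell's inequality \cite{Bo}.
\begin{enumerate}
\item[(G1)] On compact intervals, $\bB$ is the limit in probability of the lifts of the mollifications of $B$. It inherits self-similarity and stationarity of increments from $B$, and
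\[
\PP(\|\bB\|_J>a)\le C\exp(-ca^2|J|^{-2H}).
\]
\item[(G2)] For almost every path $\omega$, we have $\bB(\omega+h)=T_h\bB(\omega)$ for all $h\in\cH$.
\item[(G3)] For $1/2<a<1$ and continuous $h$,
\[
\|h\|^2_{1/a,[0,1]}\le C\iint_{[0,1]^2}\frac{|h(u)-h(v)|^2}{|u-v|^{1+2a}}\,du\,dv.
\]
\item[(G4)] If $\PP(B\in\mathcal S)\ge1/2$, then $B\in\mathcal S+\{\|h\|_\cH\le a\}$ with inner probability at least $1-e^{-a^2/2}$.
\end{enumerate}

\begin{lemma}\label{split}
Let $L$ be a linear contraction from a Euclidean space into $\cH$, with values in $C_c^\infty((0,\infty);\R^d)$. On an enlarged probability space, $\bB=T_{Lg}\bW$, where $g$ is a standard Gaussian vector and $\bW$ is a rough path independent of $g$.
\end{lemma}

\begin{proof}
Let $g'$ be the vector of Paley--Wiener integrals of the images under $L$ of an orthonormal basis. Its covariance is $L^*L$. Put $g=g'+(\mathrm{Id}-L^*L)^{1/2}g''$, where $g''$ is standard Gaussian and independent of $B$. Then $g$ is standard Gaussian, and $W=B-Lg$ is uncorrelated with $g$, hence independent of it. By (G1) and (R1), $\bW=T_{-Lg}\bB$ is the limit in probability of the lifts of the mollifications of $W$. It is therefore a function of $W$.
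\end{proof}

Given $t>0$ and an integer $K\ge t^{-2H}$, we introduce the scales and blocks
\begin{equation}\label{scales}
\begin{gathered}
\delta=K^{-\frac1{2H}},\qquad\ell=\delta/K,\qquad\varepsilon=\ell^H=K^{-H-\frac12},\\
t_k=t-\delta+k\ell,\qquad J_k=[t_{k-1},t_k]\quad(1\le k\le K).
\end{gathered}
\end{equation}
For a path $h$ and $u\in[0,1]$, put
\[
h_k(u)=\varepsilon^{-1}\big(h(t_{k-1}+\ell u)-h(t_{k-1})\big),\qquad h_k^\circ(u)=h_k(u)-uh_k(1).
\]
We call $h_k(1)$ the slope and $h_k^\circ$ the bridge of $h$ on $J_k$. The same operations make sense for rough paths, by dilation and translation. Let $v_k$ and $\mathbf b_k$ be the slope and the bridge of $\bB$ on $J_k$. The slopes are treated separately because for $H>1/2$ they can all be large at a cost much smaller than $e^{-K}$.

\begin{lemma}\label{blocks}
There is a constant $A_0$, independent of $t$ and $K$, such that
\[
\PP\Big(\sum_{k=1}^K\big(\|\mathbf b_k\|+K^{-a_H}|v_k|\big)>A_0K\Big)\le e^{-K/2}.
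\]
\end{lemma}

\begin{proof}
We first show that for $h\in\cH$,
\begin{equation}\label{cmblocks}
\sum_{k=1}^K\big(\|h_k^\circ\|_{q,[0,1]}+K^{-a_H}|h_k(1)|\big)\le C\sqrt K\,\|h\|_\cH.
\end{equation}
By lower semicontinuity we may assume that $h$ is smooth and constant outside a compact set. If $H<1/2$, then (G3) with $a=H+\frac12$ and a change of variables give
\[
\|h_k\|_{q,[0,1]}^2\le C\iint_{J_k^2}\frac{|h(u)-h(v)|^2}{|u-v|^{2H+2}}\,du\,dv.
\]
If $H=1/2$, then $\|h_k\|^2_{q,[0,1]}\le\int_{J_k}|\dot h|^2$. In both cases $\sum_k\|h_k\|_{q,[0,1]}^2\le C\|h\|_\cH^2$, and \eqref{cmblocks} follows from the Cauchy--Schwarz inequality. If $H>1/2$, then
\[
\|h_k^\circ\|_{1,[0,1]}^2\le\iint_{[0,1]^2}|\dot h_k(u)-\dot h_k(v)|^2du\,dv\le\iint_{J_k^2}\frac{|\dot h(u)-\dot h(v)|^2}{|u-v|^{2H}}\,du\,dv.
\]
By \eqref{gagliardo} applied to $\dot h$, these terms sum to at most $C\|h\|_\cH^2$. This takes care of the bridges. For the slopes, the increments of $B^i$ are positively correlated, so every sum $\sum_k\pm(B^i_{t_k}-B^i_{t_{k-1}})$ has variance at most $\delta^{2H}$. Hence
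\[
\sum_k|h_k(1)|\le C\varepsilon^{-1}\delta^H\|h\|_\cH=CK^{a_H+\frac12}\|h\|_\cH,
\]
and \eqref{cmblocks} is proved.

By (G1), the sum in the statement has expectation at most $CK$. It is therefore at most $2CK$ on a set $\mathcal S$ of paths of probability at least $1/2$, on which we may assume (G2). By (R1) and \eqref{cmblocks}, the sum is at most $A_0K$ on $\mathcal S+\{\|h\|_\cH\le\sqrt K\}$. We conclude by (G4).
\end{proof}

\subsection{Quantitative bounds at a given frequency}

The next proposition is the main estimate. It involves a single bracket, chosen according to the direction of $\xi$.

\begin{proposition}\label{core}
Let $I\ne(0)$ be a word and let $\kappa>0$. For every sufficiently small $\rho>0$ there are $C,c>0$ with the following property. Let $t>0$, and let $\xi\in\R^n$ satisfy
\[
|\xi\cdot V_I(0)|\ge\kappa|\xi|,\qquad|\xi|^{1/s(I)}\ge C(1+t^{-2H}).
\]
Then there exist $\delta\in(0,t]$ and a probability space carrying $\bB$, a $\sigma$-field $\cG$ and an event $\Omega_0$, such that:
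\begin{enumerate}
\item[(a)] the restriction of $\bB$ to $[0,t-\delta]$ is $\cG$-measurable;
\item[(b)] $\PP(\Omega_0^c)\le C\exp(-c|\xi|^{1/s(I)})$, and $C_0\|\bar\bB\|_{[t-\delta,t]}\le\rho$ on $\Omega_0$;
\item[(c)] if $\Phi$ is the flow of $\bar\bB$ over $[t-\delta,t]$, as in Section 2.3, then for $y\in\DD_\rho$, $j\in\{0,1\}$ and every $\cG$-measurable $z\in\BB_{3\rho}$,
\[
\Big|\E\Big[\one_{\Omega_0}e^{i\varphi_{y,\xi}(\Phi(z))}\big(\det\Phi'(z)\big)^j\,\Big|\,\cG\Big]\Big|\le C\exp\big(2|\xi||\im y|-c|\xi|^{1/s(I)}\big).
\]
\end{enumerate}
\end{proposition}

We fix once and for all a function $\chi\in C_c^\infty((0,2))$ with $0\le\chi\le1$ and $\chi(1)=1$, and we put $\chi_\delta(u)=\chi((u-t+\delta)/\delta)$. By \eqref{cm}, its Cameron--Martin norm is a constant multiple of $\delta^{-H}$.

\begin{proof}[Proof when $|I|=1$]
Let $I=(m)$, and write $\xi\cdot V_m(0)=\pm\omega$ with $\omega>0$. Put $h=\pm\chi_\delta e_m$, with the same sign, and choose $\delta$ so that $\|h\|_\cH^2=\omega$. Then $\delta^{-2H}$ is comparable to $|\xi|$, and $\delta\le t$ if $C$ is large. By Lemma \ref{split}, $\bB=T_{gh}\bW$, where $g$ is a centred real Gaussian variable of variance $1/\omega$, independent of $\bW$. We take $\cG=\sigma(\bW)$, so that (a) holds.

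By (R1) there is a constant $c_1\in(0,1/2)$ such that, with $a=c_1\rho$, the conditions $\|\bar\bW\|_{[t-\delta,t]}\le a$ and $|\lambda|\le3a$, $\lambda\in\C$, imply $C_0\|T_{\lambda h}\bar\bW\|_{[t-\delta,t]}\le\rho$. Let
\[
\Omega_0=\{\|\bar\bW\|_{[t-\delta,t]}\le a,\ |g|\le a\}.
\]
Since $\|\bar\bW\|_{[t-\delta,t]}\le C(\|\bB\|_{[t-\delta,t]}+|g|+\delta)$, property (b) follows from (G1).

Fix $\bW$ with $\|\bar\bW\|_{[t-\delta,t]}\le a$, and let $\Phi_\lambda$ be the flow of $T_{\lambda h}\bar\bW$ over $[t-\delta,t]$. By Proposition \ref{taylor} with $N=1$, the map $\lambda\mapsto\Phi_\lambda(z)$ is holomorphic for $|\lambda|<3a$, and
\[
\Phi_\lambda(z)=\Phi_0(z)\pm\lambda V_m(0)+O(\rho^2).
\]
By Cauchy's inequalities, $\partial_\lambda\Phi_\lambda(z)=\pm V_m(0)+O(\rho)$ for $|\lambda|\le2a$. So $\Theta(\lambda)=\varphi(\Phi_\lambda(z))$ satisfies $\Theta'=\omega+O(\rho|\xi|)$ there, and $\re\Theta'\ge\omega/2$ if $\rho$ is small. The conditional expectation in (c) equals
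\[
\sqrt{\frac\omega{2\pi}}\int_{-a}^ae^{i\Theta(\lambda)-\omega\lambda^2/2}\big(\det\Phi_\lambda'(z)\big)^jd\lambda.
\]
The determinant is holomorphic and bounded. For $\lambda=u+iv$ with $|u|\le a$ and $0\le v\le a$, the integrand has modulus at most
\[
C|e^{i\Theta(u)}|\exp\Big(-\frac\omega2(v+u^2-v^2)\Big)\le Ce^{2|\xi||\im y|}\exp\Big(-\frac{\omega v}4-\frac{\omega u^2}2\Big).
\]
We replace $[-a,a]$ by the other three sides of this rectangle. On them the last exponential is at most $e^{-\omega a^2/2}$, which proves (c).
\end{proof}

\begin{proof}[Proof when $|I|\ge2$]
Write $s=s(I)$ and put
\[
N=\lceil4s\rceil,\qquad\theta=\frac\pi{\xi\cdot V_I(0)},\qquad K=\lfloor|\theta|^{-1/s}\rfloor.
\]
Then $N\ge|I|$, and $K$ is comparable to $|\xi|^{1/s}$. If $C$ is large, then $K$ is large and $K\ge t^{-2H}$. We use the notation \eqref{scales}.

\emph{Step 1: independent loops.} Let $E$ be the space given by Proposition \ref{switch}. For $g=(g_1,\dots,g_K)\in E^K$ put
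\[
Lg=\sum_{k=1}^K\varepsilon\,g_k\Big(\frac{\cdot-t_{k-1}}\ell\Big).
\]
The terms have disjoint supports. By \eqref{cm}, scaling and the inequality $|\lambda|^{2H+1}\le1+\lambda^4$,
\[
\|Lg\|_\cH^2\le C_1\sum_{k=1}^K\big(\|g_k\|_{L^2}^2+\|g_k''\|_{L^2}^2\big),
\]
with $C_1$ depending only on $H$. Give $E$ the Euclidean norm defined by $|h|^2=C_1(\|h\|^2_{L^2}+\|h''\|^2_{L^2})$, and let $\gamma$ be its standard Gaussian measure. By Lemma \ref{split}, $\bB=T_{Lg}\bW$, where $\bW,g_1,\dots,g_K$ are independent and each $g_k$ has law $\gamma$.

The slope of $\bW$ on $J_k$ is $v_k$, and its bridge is $\bx_k=T_{-g_k}\mathbf b_k$. Call the block $J_k$ \emph{good} if
\[
\|\bx_k\|+K^{-a_H}|v_k|\le A_1.
\]
This condition depends only on $\bW$. We have $\|\bx_k\|\le C(\|\mathbf b_k\|+|g_k|)$, and $\PP(\sum_k|g_k|>CK)\le e^{-K}$ by independence. By Lemma \ref{blocks}, we can fix $A_1$ so that at least $K/2$ blocks are good, except on an event of probability at most $2e^{-K/2}$.

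\emph{Step 2: coin tosses.} Let $\Gamma_k$ be the linear map of $\R^{d+1}$ given by
\[
\Gamma_ke_0=\ell e_0+\varepsilon\sum_{i=1}^dv_k^ie_i,\qquad\Gamma_ke_i=\varepsilon e_i\quad(1\le i\le d),
\]
extended to an automorphism of the truncated tensor algebra. Up to a change of time, $\bar\bB|_{J_k}$ is the image under $\Gamma_k$ of the path $T_{g_k}\bx_k$ with time added. Hence
\begin{equation}\label{blocksig}
S_N(\bar\bB|_{J_k})=\Gamma_kS(T_{g_k}\bx_k).
\end{equation}
Put $Z_k=\theta\,\Gamma_k^{-1}e_I\in\fg'$. We have $\Gamma_k^{-1}e_i=\varepsilon^{-1}e_i$ for $i\geq1$ and $\Gamma_k^{-1}e_0=\ell^{-1}(e_0-\sum_iv_k^ie_i)$. So on a good block, by the definition of $s(I)$,
\[
|Z_k|\le C|\theta|\,\varepsilon^{-n_1}\big(\ell^{-1}K^{a_H}\big)^{n_0}=C|\theta|K^s\le C.
\]
We apply Proposition \ref{switch} with $A$ larger than this constant and than $A_1$.

By \eqref{minor}, given $\bW$, the variables $g_k$ can be generated independently in the following way. If $J_k$ is not good, we draw $g_k$ from $\gamma$. If it is good, we declare it \emph{active} with probability $\pi_0$. On an active block we draw $g_k^0$ from $\nu$, put $g_k^1=\tau(g_k^0,\bx_k,Z_k)$, toss a fair coin $\sigma_k\in\{0,1\}$, and set $g_k=g_k^{\sigma_k}$. On a good block that is not active, we draw $g_k$ from the normalized difference of the two sides of \eqref{minor}.

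Let $\cG$ be generated by all these data except the coins $\sigma_k$. Property (a) is clear. Let $M$ be the number of active blocks. By Step 1 and the Chernoff bound, $\PP(M<\pi_0K/4)\le Ce^{-cK}$. Given $\cG$, the path $\bB$ is one of $2^M$ equally likely paths $\bB^\sigma$, indexed by the values of the coins.

\emph{Step 3: all these paths are small.} Each $\bB^\sigma$ is a translate of $\bB$ by a path $w$ which vanishes at all the $t_k$ and has $q$-variation at most $C\varepsilon$ on each block. For such a path,
\[
\|w\|_{q,[t-\delta,t]}\le2\Big(\sum_k\|w\|_{q,J_k}^q\Big)^{1/q}\le CK^{\frac1q-H-\frac12},
\]
and this tends to $0$ as $K\to\infty$. Define the $\cG$-measurable event
\[
\Omega_0=\{M\ge\pi_0K/4\}\cap\{C_0\|\bar\bB^\sigma\|_{[t-\delta,t]}\le\rho\text{ for all }\sigma\}.
\]
For large $K$, by (R1), the second condition holds as soon as $\|\bB\|_{[t-\delta,t]}\le c\rho$. Since $\delta^{-2H}=K$, (G1) gives $\PP(\Omega_0^c)\le Ce^{-cK}$. This proves (b).

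\emph{Step 4: cancellation.} On $\Omega_0$ we apply Theorem \ref{cancel}. The path $\by$ is the restriction to $[t-\delta,t]$ of $\bar\bB^\sigma$ with $\sigma=(0,\dots,0)$, and the substitutions are those of $g_k^1$ for $g_k^0$ on the active blocks. By \eqref{pair} and \eqref{blocksig}, each substitution multiplies the signature of the block on the right by $\exp(\Gamma_kZ_k)=\exp(\theta e_I)$. Both versions of an active block have norm at most $C(\ell+\varepsilon K^{a_H})\le CK^{-1/2}$, and for large $K$
\[
(2CK^{-1/2})^{N+1}\le(K+1)^{-2s}\le\theta^2.
\]
Finally $M\le K$, and $K/|\xi|\to0$ because $s>1$. So the theorem applies. It gives (c), since $2^{-M}\le e^{-cK}$ on $\Omega_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
There are finitely many words $I\neq(0)$ with $s(I)\le s$. By compactness of the sphere, there is $\kappa>0$ such that every $\xi$ satisfies $|\xi\cdot V_I(0)|\ge\kappa|\xi|$ for one of them. Fix $\rho\le r_0/20$ so small that Proposition \ref{core} applies to each of these words, both for the given fields and after $V_0$ is replaced by $-V_0$. For each of the measures $\mu$ below we shall prove that
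\begin{equation}\label{goal}
|\cF\mu(y,\xi)|\le Ce^{Ct^{-2H}}\exp\big(2|\xi||\im y|-c|\xi|^{1/s}\big),\qquad y\in\DD_\rho,\ \xi\in\R^n.
\end{equation}
When $|\xi|^{1/s}\le C(1+t^{-2H})$, this follows from \eqref{modulus}. For the other $\xi$, Proposition \ref{core} is available.

1. Let $\mu$ be the law of $X_t^x$. Let $G\in\cG$ be the event that the solution exists at time $t-\delta$ and belongs to $\BB_{3\rho}$ at that time. We split the expectation defining $\cF\mu$ into three parts. The part on $\Omega_0^c$ is bounded by (b) and \eqref{modulus}. On $\Omega_0\cap G$ we have $X_t^x=\Phi(X^x_{t-\delta})$, and we use (c) with $j=0$. On $\Omega_0\cap G^c$, the solution cannot be in $\BB_{2\rho}$ at time $t$, since running the equation backwards would place $X^x_{t-\delta}$ in $\BB_{3\rho}$. By \eqref{modulus}, this last part is at most $\exp(2|\xi||\im y|-\rho^2|\xi|)$. This proves \eqref{goal}, and Lemma \ref{fbi} gives the first assertion.

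2. Put $u(x)=\E f(X_t^x)$ and $\mu=\one_{\BB_{2\rho}}u\,dx$. The process $(B_{t-v}-B_t)_v$ is a fractional Brownian motion, and its lift is the time reversal of $\bB$. We apply Proposition \ref{core} to this process and to the fields $-V_0,V_1,\dots,V_d$. Then $\Phi$ is the inverse of the flow of $\bar\bB$ over $[0,\delta]$. Let $F(z)$ be the value of $f$ at time $t$ on the solution of \eqref{sde} which starts from $z$ at time $\delta$, with $F(z)=0$ in case of explosion. By (a), $F$ is $\cG$-measurable.

On $\Omega_0$ we have $f(X_t^x)=F(\Phi^{-1}(x))$ for $x\in\BB_{2\rho}$, and $\BB_{2\rho}\subset\Phi(\BB_{3\rho})\subset\BB_{4\rho}$. By (b), \eqref{modulus} and a change of variables, $\cF\mu(y,\xi)$ differs from
\[
\int_{\BB_{3\rho}}\E\big[F(z)\one_{\Omega_0}e^{i\varphi(\Phi(z))}\det\Phi'(z)\big]dz
\]
by a term bounded by the right side of \eqref{goal}. The integral itself is bounded by (c) with $j=1$. So \eqref{goal} holds. By Lemma \ref{fbi}, $u$ agrees almost everywhere near $0$ with a function satisfying the stated bounds.

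If $f$ is continuous, so is $u$, and the agreement holds everywhere. By the Arzel\`a--Ascoli theorem, the set of $f$ with $|f|\le1$ for which $u$ itself satisfies the bounds is closed under pointwise limits of sequences. It therefore contains all Borel $f$ with $|f|\le1$.
\end{proof}

\begin{remark}
When $s=1$, the Taylor series of $p_t(x,\cdot)$ at $x_*$ converges to the density on a ball whose radius is independent of $t$ and $x$. The radius of convergence can be finite, as the example $X_t=\sinh B_t$ shows. When $s>1$, fix $t$ and truncate the series at an order $k$ close to $c|y-x_*|^{-1/(s-1)}$, with $c$ small. Theorem \ref{main} shows that the error at the point $y$ is $O(e^{-k})$.
\end{remark}

\begin{remark}
The bound \eqref{goal} is uniform in $x$ and in $t\ge1$, and it passes to weak limits. So every weak limit of the laws of $X_t^x$ as $t\to\infty$ has a density of class $G^s$ near $x_*$. This applies to the limit laws obtained in \cite{HP}, when the vector fields are analytic.
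\end{remark}

\subsection{The M\'etivier example and optimality}

Let $r\ge2$ be an integer. On $\R^3$ consider the vector fields
\begin{equation}\label{example}
V_0=0,\qquad V_1=\partial_1,\qquad V_2=\partial_2,\qquad V_3=x_1^{r-2}x_2\,\partial_3,\qquad V_4=x_3\,\partial_3.
\end{equation}
The word $I=(1,\dots,1,2,3)$ of length $r$ gives $V_I=(r-2)!\,\partial_3$. So Theorem \ref{main} applies at every point, with $s=r(H+\frac12)$. We keep this value of $s$ and fix $t>0$; constants may now depend on $t$. The solution starting from the origin is $X_t=(B_t^1,B_t^2,Y)$, where
\[
Y=\int_0^tf_u\,dB_u^3,\qquad f_u=e^{B_t^4-B_u^4}(B_u^1)^{r-2}B_u^2.
\]

For a deterministic function $g$, the variance of the Wiener integral $\int g\,dB^3$ is
\[
\|g\|_*^2=c'_H\int_\R|\lambda|^{1-2H}|\hat g(\lambda)|^2d\lambda.
\]
Fix $\beta$ with $\max(0,\frac12-H)<\beta<H$. Write $[g]_J$ for the $\beta$-H\"older seminorm on an interval $J$, and put $|g|_J=\sup_J|g|+|J|^\beta[g]_J$. This norm is submultiplicative, and
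\begin{equation}\label{wiener}
\|g\one_J\|_*\le C|J|^H|g|_J.
\end{equation}
For $H<1/2$ this follows from \eqref{gagliardo} with $a=\frac12-H$. For $H\ge1/2$ it holds even with $\sup_J|g|$ in place of $|g|_J$, because the increments of $B^3$ are nonnegatively correlated.

Given $(B^1,B^2,B^4)$, the variable $Y$ is centred Gaussian, with standard deviation
\[
\Sigma=\|f\one_{[0,t]}\|_*.
\]
To see this, replace $B$ by its convolution with an even mollifier $\varrho_\eta$, and let $f^\eta$ be the corresponding integrand. Then $Y$ is replaced by the Wiener integral of $\varrho_\eta*(f^\eta\one_{[0,t]})$. These variables converge in probability to $Y$, by (G1). The integrands converge to $f\one_{[0,t]}$ for $\|\cdot\|_*$, by \eqref{wiener} and because $f^\eta\to f$ in $\beta$-H\"older norm.

\begin{lemma}\label{smallball}
There is $C>0$ such that for all large integers $K$, with $\varepsilon=K^{-H-1/2}$,
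\[
\PP\big(|B_t^1|\le\varepsilon,\ |B_t^2|\le\varepsilon,\ \Sigma\le CK^{\frac12-s}\big)\ge\exp(-CK\log^2K).
\]
\end{lemma}

\begin{proof}
We use the notation \eqref{scales}. We also use the Gaussian correlation inequality \cite{Ro}: under a centred Gaussian measure, the probability of a finite intersection of closed symmetric convex sets is at least the product of their probabilities.

Let $\mathcal C$ be the set of real paths $w$ with $w_0=0$ and $[w]_{[0,t]}\le A$. Let $\mathcal C'\subset\mathcal C$ be the set of those which also satisfy
\[
|w_{t_k}|\le\varepsilon,\qquad\ell^\beta[w]_{J_k}\le A\varepsilon\qquad(1\le k\le K).
\]
By self-similarity, we can fix $A$ so that a one-dimensional fractional Brownian motion satisfies each of the H\"older conditions with probability at least $1/2$. Each condition $|w_{t_k}|\le\varepsilon$ has probability at least $c\varepsilon$. Hence $\PP(B^1\in\mathcal C')\ge e^{-CK\log K}$.

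Let $h=(s\log K)\chi_\delta$, so that $\|h\|_\cH^2\le CK\log^2K$. By the Cameron--Martin formula and the symmetry of $\mathcal C$,
\[
\PP(B^4+h\in\mathcal C)\ge\tfrac12e^{-\|h\|_\cH^2/2}\ge e^{-CK\log^2K}.
\]
The function $h$ vanishes on $[0,t-\delta]$, attains its maximum $s\log K$ at $t$, and satisfies $\ell|\dot h|\le C$. So on the last event,
\[
\big|e^{B_t^4-B_\cdot^4}\big|_{[0,t-\delta]}\le CK^{-s},\qquad\big|e^{B_t^4-B_\cdot^4}\big|_{J_k}\le C.
\]

Now fix $B^1$ and $B^4$ in these two events. The mean $\bar f_k$ of $f$ over $J_k$ is a linear functional of $B^2$ with variance at most $C$. So $|\bar f_k|\le K^{-s}$ with probability at least $cK^{-s}$. By the correlation inequality, with conditional probability at least $e^{-CK\log K}$ we have $B^2\in\mathcal C'$ and $|\bar f_k|\le K^{-s}$ for all $k$.

We have found an event of probability at least $e^{-CK\log^2K}$ on which $|B^1_t|,|B^2_t|\le\varepsilon$ and
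\[
|f|_{[0,t-\delta]}\le CK^{-s},\qquad|f|_{J_k}\le C\varepsilon^{r-1},\qquad|\bar f_k|\le K^{-s}\qquad(1\le k\le K).
\]
It remains to bound $\Sigma$ on this event. By \eqref{wiener}, the interval $[0,t-\delta]$ contributes at most $CK^{-s}$. If $H\le1/2$, then \eqref{gagliardo}, or orthogonality when $H=1/2$, gives
\[
\|f\one_{[t-\delta,t]}\|_*^2\le2\sum_k\|f\one_{J_k}\|_*^2\le CK\ell^{2H}\varepsilon^{2r-2}=CK\varepsilon^{2r}.
\]
If $H>1/2$, write $f\one_{[t-\delta,t]}=\sum_k\bar f_k\one_{J_k}+\dot F$, where $F$ vanishes outside $[t-\delta,t]$ and at every $t_k$. The first term has norm at most $CK^{-s}$. We have $|\dot F|\le C\varepsilon^{r-1}$ and $|F|\le C\ell\varepsilon^{r-1}$. By H\"older's inequality on the Fourier side,
\[
\|\dot F\|_*^2\le C\|\dot F\|_{L^2}^{3-2H}\|F\|_{L^2}^{2H-1}\le C\delta\,\ell^{2H-1}\varepsilon^{2r-2}=CK\varepsilon^{2r}.
\]
Since $\varepsilon^r=K^{-s}$, in both cases $\Sigma\le CK^{\frac12-s}$.
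\end{proof}

\begin{theorem}\label{sharp}
Let $H\in(1/4,1)$, $r\ge2$ and $t>0$. For the vector fields \eqref{example}, the density $p_t(0,\cdot)$ belongs to $G^{r(H+1/2)}$ on $\R^3$. If $s'<r(H+\frac12)$, it does not belong to $G^{s'}$ on any neighbourhood of the origin.
\end{theorem}

\begin{proof}
The first assertion follows from Theorem \ref{main}. Let $D\subset\R^2$ be any closed disc centred at $0$, and put
\[
Q(v)=\int_Dp_t\big(0,(y_1,y_2,v)\big)\,dy_1dy_2.
\]
The function $Q$ is smooth and integrable. Let $G_\eta$ be the centred Gaussian density of variance $\eta$. Since $Y$ is conditionally Gaussian,
\[
(Q*G_\eta)(v)=\E\big[\one_D(B^1_t,B^2_t)\,G_{\Sigma^2+\eta}(v)\big].
\]
We differentiate $2k$ times at $v=0$ and let $\eta\downarrow0$. By monotone convergence,
\[
|Q^{(2k)}(0)|=\frac{1\cdot3\cdots(2k-1)}{\sqrt{2\pi}}\,\E\big[\one_D(B^1_t,B^2_t)\,\Sigma^{-2k-1}\big].
\]
By Lemma \ref{smallball}, for all large $K$ this is at least
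\[
c\,k!\,\big(cK^{s-\frac12}\big)^{2k+1}e^{-CK\log^2K}.
\]
The choice $K=\lfloor k/\log^2k\rfloor$ gives
\[
\log|Q^{(2k)}(0)|\ge(2s+o(1))\,k\log k.
\]
If $p_t(0,\cdot)$ were of class $G^{s'}$ near the origin, then for a small enough disc $D$ the left side would be at most $(2s'+o(1))\,k\log k$. Hence $s'\ge s$.
\end{proof}

\begin{remark}
Theorem \ref{sharp} settles the optimal order for the density when the noise fields satisfy H\"ormander's condition by themselves. We do not claim that the index $s(I)$ is optimal for words containing the letter $0$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABC} P. Albano, A. Bove, G. Chinni, Minimal microlocal Gevrey regularity for ``sums of squares'', \emph{Int. Math. Res. Not.} (2009), 2275--2302.

\bibitem{BR} V. Bally, C. Rey, Approximation of Markov semigroups in total variation distance, \emph{Electron. J. Probab.} 21 (2016).

\bibitem{BH} F. Baudoin, M. Hairer, A version of H\"ormander's theorem for the fractional Brownian motion, \emph{Probab. Theory Related Fields} 139 (2007), 373--395.

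\bibitem{BNOT} F. Baudoin, E. Nualart, C. Ouyang, S. Tindel, On probability laws of solutions to differential systems driven by a fractional Brownian motion, \emph{Ann. Probab.} 44 (2016), 2554--2590.

\bibitem{BOZ} F. Baudoin, C. Ouyang, X. Zhang, Smoothing effect of rough differential equations driven by fractional Brownian motions, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 52 (2016), 412--428.

\bibitem{BZ} F. Baudoin, X. Zhang, Taylor expansion for the solution of a stochastic differential equation driven by fractional Brownian motions, \emph{Electron. J. Probab.} 17 (2012); arXiv:1112.2760.

\bibitem{BA} G. Ben Arous, Flots et s\'eries de Taylor stochastiques, \emph{Probab. Theory Related Fields} 81 (1989), 29--77.

\bibitem{Bo} C. Borell, The Brunn--Minkowski inequality in Gauss space, \emph{Invent. Math.} 30 (1975), 207--216.

\bibitem{CF} T. Cass, P. Friz, Densities for rough differential equations under H\"ormander's condition, \emph{Ann. of Math.} 171 (2010), 2115--2141.

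\bibitem{CHLT} T. Cass, M. Hairer, C. Litterer, S. Tindel, Smoothness of the density for solutions to Gaussian rough differential equations, \emph{Ann. Probab.} 43 (2015), 188--239.

\bibitem{CLL} T. Cass, C. Litterer, T. Lyons, Integrability and tail estimates for Gaussian rough differential equations, \emph{Ann. Probab.} 41 (2013), 3026--3050.

\bibitem{Ch} M. Christ, Intermediate optimal Gevrey exponents occur, \emph{Comm. Partial Differential Equations} 22 (1997), 359--379.

\bibitem{CQ} L. Coutin, Z. Qian, Stochastic analysis, rough path analysis and fractional Brownian motions, \emph{Probab. Theory Related Fields} 122 (2002), 108--140.

\bibitem{DZ} M. Derridj, C. Zuily, Sur la r\'egularit\'e Gevrey des op\'erateurs de H\"ormander, \emph{J. Math. Pures Appl.} 52 (1973), 309--336.

\bibitem{Do} D. Dolgopyat, On decay of correlations in Anosov flows, \emph{Ann. of Math.} 147 (1998), 357--390.

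\bibitem{FZ} Q. Feng, X. Zhang, Taylor expansions and Castell estimates for solutions of stochastic differential equations driven by rough paths, arXiv:1209.4624.

\bibitem{FP} N. Fournier, J. Printems, Absolute continuity for some one-dimensional processes, \emph{Bernoulli} 16 (2010), 343--360.

\bibitem{FV} P. Friz, N. Victoir, \emph{Multidimensional Stochastic Processes as Rough Paths}, Cambridge University Press, 2010.

\bibitem{GOT} X. Geng, C. Ouyang, S. Tindel, Precise local estimates for differential equations driven by fractional Brownian motion: hypoelliptic case, \emph{Ann. Probab.} 50 (2022), 649--687.

\bibitem{HP} M. Hairer, N. Pillai, Regularity of laws and ergodicity of hypoelliptic SDEs driven by rough paths, \emph{Ann. Probab.} 41 (2013), 2544--2598.

\bibitem{HN} Y. Hu, D. Nualart, Differential equations driven by H\"older continuous functions of order greater than $1/2$, in \emph{Stochastic Analysis and Applications}, Abel Symp. 2, Springer, 2007, 399--413.

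\bibitem{KS} S. Kusuoka, D. Stroock, Applications of the Malliavin calculus III, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 34 (1987), 391--442.

\bibitem{MT} P. Malliavin, S. Taniguchi, Analytic functions, Cauchy formula, and stationary phase on a real abstract Wiener space, \emph{J. Funct. Anal.} 143 (1997), 470--528.

\bibitem{Me} G. M\'etivier, Non-hypoellipticit\'e analytique pour $D_x^2+(x^2+y^2)D_y^2$, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 292 (1981), 401--404.

\bibitem{Nu} E. Nummelin, A splitting technique for Harris recurrent Markov chains, \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978), 309--318.

\bibitem{Ro} T. Royen, A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions, \emph{Far East J. Theor. Stat.} 48 (2014), 139--145.

\bibitem{Sj} J. Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque 95, 1982.

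\end{thebibliography}

\end{document}
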